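\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[width=150mm,height=220mm,centering]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Uniqueness and classification for the HLS inequality]
{Uniqueness of Extremizers and Classification of Positive Solutions for the Hardy--Littlewood--Sobolev Inequality of Every Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

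\begin{document}
\begin{abstract}
We consider the Hardy--Littlewood--Sobolev inequality in its whole range:
$n\ge1$, $0<\alpha<n$, and $p,r>1$ with $p^{-1}+r^{-1}=1+\alpha/n$.
We show that its normalized nonnegative extremizing pairs form one orbit
under translations and dilations. The same holds for all positive locally
bounded solutions of the Euler--Lagrange system, with no assumption on
energy, decay, or symmetry. The linearized system has no zero modes besides
the $n+1$ generated by the symmetries. For $\alpha<2$ the radial kernel is
not totally positive. We use instead a comparison principle, obtained by
transplanting the core of an arbitrary decreasing solution into an
extremizer. Nondegeneracy and an identity for segments of superlevel sets
then remove the symmetry and energy hypotheses.
\end{abstract}
\maketitle

\section{Introduction and main results}

Extremizers of the Hardy--Littlewood--Sobolev (HLS) inequality exist for all
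admissible exponents, but formulas for them are available in the conformal
case only. For the other exponents one would like to know whether the
extremizer is essentially unique, whether it is nondegenerate, and whether
its Euler--Lagrange system has further positive solutions. This paper
settles these questions for all dimensions, orders, and exponents.

Throughout,
\begin{equation}\label{eq:range}
 n\ge1,\quad 0<\alpha<n,\quad \lambda=n-\alpha,\quad 1<p,r<\infty,\quad
 \frac1p+\frac1r=1+\frac\alpha n .
\end{equation}
Put
\[
 TH(x)=\int_{\R^n}\frac{H(y)}{|x-y|^{\lambda}}\dd y,\qquad
 \cJ(F,H)=\int_{\R^n}F\,TH,\qquad
 C_\sharp=\sup_{\|F\|_p=\|H\|_r=1}\cJ(F,H).
\]
By a theorem of Lieb \cite[Theorem~2.3]{Lieb}, some pair of nonnegative
functions attains the supremum. We call it a \emph{normalized extremizing
pair}. Set
\[
 P=\frac1{p-1},\qquad Q=\frac1{r-1},\qquad a=\frac n{P+1},\qquad b=\frac n{Q+1},
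\]
so that $a+b=\lambda$, $aP=b+\alpha$, $bQ=a+\alpha$, and $PQ>1$.
If $(F,H)$ is a normalized extremizing pair, the equality case of H\"older's
inequality shows that
\begin{equation}\label{eq:amplitude}
 U=C_\sharp^{-(Q+1)/(PQ-1)}F^{p-1},\qquad V=C_\sharp^{-(P+1)/(PQ-1)}H^{r-1}
\end{equation}
solve
\begin{equation}\label{eq:EL}
 U=T(V^Q),\qquad V=T(U^P).
\end{equation}

\subsection{Earlier classification and nondegeneracy results}
For $p=r$, Lieb found the extremizers, and Chen, Li and Ou \cite{CLO2} and
Li \cite{Li} classified the regular positive solutions of the scalar
equation. For its linearization see \cite{DPS}. For general exponents, radial
symmetry of finite-energy solutions of \eqref{eq:EL} is due to Chen, Li and
Ou \cite{CLO1} and, in the whole range, to Hang \cite{Hang}. Cheng, Huang and
Li \cite{CHL} asked whether the positive solution is essentially unique.

For $\alpha=2$, ground states are unique by Hulshof and van der Vorst
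\cite{HV} and nondegenerate by Frank, Kim and Pistoia \cite{FKP}.
Two recent preprints are closest to the present work. Guo, Hu, Peng and Yuan
\cite{GHPY} classified all positive classical solutions for $\alpha=2$.
Lu \cite{Lu} proved uniqueness of extremizers, uniqueness of finite-energy
solutions, and radial nondegeneracy for $n\ge3$ and $2\le\alpha<n$.
Lu's proof rests on total positivity of the radial kernel, which is false
for every $\alpha<2$. To our knowledge, for $p\ne r$ uniqueness of
extremizers was open when $\alpha<2$, hence for all orders in dimensions one
and two. Classification without finite energy was open when $\alpha\ne2$.

\subsection{Uniqueness, classification, and nondegeneracy}
We use two results of Hang \cite[Proposition~2.2 and Theorem~1.1]{Hang},
both valid under \eqref{eq:range}. A nonzero nonnegative solution of
\eqref{eq:EL} with $U\in L^{P+1}_{\rm loc}$ is smooth. If moreover
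$U\in L^{P+1}(\R^n)$, then $U$ and $V$ are radial and strictly decreasing
about one point. A solution \eqref{eq:amplitude} centered at the origin will
be called a \emph{ground state}. We fix one, $(U_*,V_*)$, coming from the
pair $(F_*,H_*)$.

\begin{theorem}[Uniqueness of extremizers]\label{thm:main}
Assume \eqref{eq:range}. The normalized extremizing pairs are exactly
\[
 \bigl(\rho^{n/p}F_*(\rho(\cdot-x_0)),\ \rho^{n/r}H_*(\rho(\cdot-x_0))\bigr),
 \qquad \rho>0,\quad x_0\in\R^n .
\]
\end{theorem}

\begin{theorem}[Classification without finite energy]\label{thm:all}
Assume \eqref{eq:range}. Let $(U,V)$ be a nonzero nonnegative solution of
\eqref{eq:EL} with $U\in L^{P+1}_{\rm loc}(\R^n)$. Then, for some $\rho>0$
and $x_0\in\R^n$,
\begin{equation}\label{eq:orbit}
 U(x)=\rho^aU_*(\rho(x-x_0)),\qquad V(x)=\rho^bV_*(\rho(x-x_0)).
\end{equation}
\end{theorem}

The exponent $P+1$ cannot be lowered, because suitable multiples of
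$|x|^{-a}$ and $|x|^{-b}$ solve \eqref{eq:EL}. Through the integral
representation in \cite[Proposition~1.1]{MW}, the theorem also classifies
the positive classical solutions of the critical fractional Lane--Emden
system.

\begin{theorem}[Nondegeneracy]\label{thm:nondeg}
Assume \eqref{eq:range}. Suppose that
$\int(U_*^P|\dot U|+V_*^Q|\dot V|)<\infty$ and
\[
 \dot U=Q\,T(V_*^{Q-1}\dot V),\qquad \dot V=P\,T(U_*^{P-1}\dot U).
\]
Then $(\dot U,\dot V)$ is a linear combination of
$(aU_*+x\cdot\nabla U_*,\ bV_*+x\cdot\nabla V_*)$ and
$(\partial_iU_*,\partial_iV_*)$, $1\le i\le n$.
\end{theorem}

By H\"older's inequality, the hypothesis covers the energy space
$L^{P+1}\times L^{Q+1}$.

\subsection{Method and scope}
The main new ingredient is Lemma~\ref{lem:compare}. We measure the
concentration of a decreasing solution at radius $R$ by dividing its power
mean on $B_R$ by its value on $\partial B_R$. For $\alpha\le2$ these
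quotients obey a strict comparison principle, provided the more concentrated
solution is a ground state. A linear counterpart, Lemma~\ref{lem:radial},
gives radial nondegeneracy for all orders. For $\alpha>2$ we shorten the
sign-change argument of \cite{Lu} and extend it to infinite energy.

To pass from decreasing solutions to arbitrary ones we follow the plan of
\cite{GHPY}: isolation of the ground state, a nonnegative symmetry defect,
and a covering argument. The defect comes from the interval comparison
introduced by OpenAI \cite{OpenAI} for the subcritical Lane--Emden problem,
and adapted to Riesz kernels by Mei and Wei \cite{MW} and Le \cite{Le}.
We prove the isolation theorem and the defect estimate for every order, and
our proofs use no theorem from these preprints. The convergence theorem of
\cite{Lu} for the alternating iteration is not extended here.

Section~\ref{sec:apriori} collects a priori estimates.
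Theorem~\ref{thm:main} is proved in Section~\ref{sec:radial},
Theorem~\ref{thm:nondeg} in Section~\ref{sec:linear}, and
Theorem~\ref{thm:all} in Sections~\ref{sec:isolation}
and~\ref{sec:segments}.

\section{Mass bounds, compactness, and tail estimates}\label{sec:apriori}

From now on a \emph{solution} is a positive continuous, hence smooth,
solution of \eqref{eq:EL}. Its sources are $f=U^P$ and $g=V^Q$, with
subscripts as needed. It is \emph{decreasing} if $U$ and $V$ are radial and
nonincreasing about the origin. Translations and dilations act as in
\eqref{eq:orbit}. Interchanging the components, we assume
\[
 P\le Q,\qquad\text{so that}\qquad Q>1,\quad a\ge b .
\]
We write $\br x=1+|x|$ and identify radial functions with their profiles.
The first lemma is standard.

\begin{lemma}[Universal mass bounds]\label{lem:mass}
There is $C=C(n,\alpha,p)$ such that, for every solution and every ball
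$B=B_R(x)$,
\[
 \int_Bg\le CR^b,\qquad T(g\one_{B^c})(x)\le CR^{-a},\qquad
 \int_BU\le CR^{n-a}.
\]
The same holds with $(f,V,b,a)$ in place of $(g,U,a,b)$.
\end{lemma}
\begin{proof}
If $R=1$, then $U\ge2^{-\lambda}\int_Bg$ and $V\ge2^{-\lambda}\int_Bf$ on
$B$. Hence $\int_Bg\ge c(\int_Bg)^{PQ}$, and $\int_Bg\le C$. Dilation gives
the first bound for all $R$. Summing it over dyadic annuli gives the second.
For the third, split $g$ at $\partial B_{2R}(x)$ and use the first two.
\end{proof}

\begin{lemma}[Gradient bound]\label{lem:lip}
Let $U,V$ be positive and smooth, with $U=c_1T(V^Q)$ and $V=c_2T(U^P)$.
If $c_1,c_2\le M$ and $U,V\le M$ on $B_2$, then the gradients of
$U,V,U^P,V^Q$ are bounded on $B_1$ by a constant $C(n,\alpha,p,M)$.
\end{lemma}
\begin{proof}
As in \cite{Hang}, Minkowski's inequality allows us to include $P<1$.
Suppose that $V$ is bounded in $C^{0,s}(B_R)$, where $0\le s\le1$ and
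$1<R\le2$. Let $R'<R$, and let $\chi\in C_c^\infty(B_R;[0,1])$ equal one
near $\overline{B_{R'}}$. The function $W=c_1T((1-\chi^Q)V^Q)\le U$
satisfies $|\nabla W|\le CW$ on $B_{R'}$, so $W^{1/Q}$ is Lipschitz there.
Minkowski's inequality, applied to
\[
 U(x)^{1/Q}=\Bigl(c_1\int|y|^{-\lambda}(\chi V)(x-y)^Q\dd y+W(x)\Bigr)^{1/Q},
\]
bounds $U^{1/Q}$ in $C^{0,s}(B_{R'})$. Since $Q>1$ and $PQ>1$, it bounds $U$
and $U^P$ as well. Now split the second equation in the same way. On
compactly supported H\"older functions, $T$ gains every order less than
$\alpha$. So $V$ is bounded in $C^{0,\min\{1,s+\alpha/2\}}$ on any smaller
ball. Starting from $s=0$, we reach $s=1$ in finitely many steps.
\end{proof}

These lemmas give \emph{compactness}. Consider a sequence of solutions that
is bounded on each ball, with $U(0)+V(0)$ bounded away from zero. A
subsequence converges locally uniformly, and by the tail bound in
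Lemma~\ref{lem:mass} the limit is a solution.

As in \cite{Lu}, we attach to a solution the measures and operators
\begin{equation}\label{eq:C}
 \dd\mu=U^{P+1}\dd x,\quad \dd\nu=V^{Q+1}\dd x,\quad
 \cC k=\frac{T(gk)}U,\quad \cC^*h=\frac{T(fh)}V .
\end{equation}
Both operators are averages, and $\int h\,\cC k\dd\mu=\int k\,\cC^*h\dd\nu$.
Thus they preserve integrals and contract all $L^q$ norms. If $(hU,kV)$ is a
second solution, then by Jensen's inequality
\begin{equation}\label{eq:ratio}
 h=\cC(k^Q)\ge(\cC k)^Q,\qquad k=\cC^*(h^P).
\end{equation}

For $\alpha\ge2$, sharper versions of the next lemma are given in
\cite{HV} and \cite[Section~3]{Lu}.

\begin{lemma}[Tails of a ground state]\label{lem:tails}
For a ground state $(U,V)$ there is $\varepsilon>0$ such that
\begin{gather*}
 V\le C\br x^{-b-\varepsilon},\qquad g\le C\br x^{-n-\varepsilon},\qquad
 \lim_{|x|\to\infty}|x|^\lambda U=\|g\|_1,\\
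 |\nabla U|/U+|\nabla V|/V\le C\br x^{-1}.
\end{gather*}
The bounded functions $h_*=a+x\cdot\nabla U/U$ and $k_*=b+x\cdot\nabla V/V$
have negative limits at infinity, and
\begin{equation}\label{eq:mode}
 h_*=Q\,\cC k_*,\qquad k_*=P\,\cC^*h_* .
\end{equation}
\end{lemma}
\begin{proof}
Fix $\kappa$ with $b/Q<\kappa<\min\{a,bP\}$. Since $V\in L^{Q+1}$ is
decreasing, $|x|^bV\to0$ at infinity. For $\delta>0$ put
$w=|x|^{-\kappa}+\delta$ and $A=\sup|x|^bV/w<\infty$. For any $\eta>0$ we
have $|x|^bV\le\eta$ outside a ball, so
\[
 g\le\bigl(C_\eta+\eta^{Q-1/P}A^{1/P}\bigr)w^{1/P}|x|^{-bQ}.
\]
For $\alpha<s<n$, $T|x|^{-s}$ is a multiple of $|x|^{\alpha-s}$. We apply
this with $s=bQ,\ bQ+\kappa/P$ in the first equation and with
$s=aP,\ aP+\kappa$ in the second. The result is
$A\le C_\eta'+C\eta^{PQ-1}A$, with constants independent of $\delta$.
Take $\eta$ small and let $\delta\to0$. Then $V\le C|x|^{-b-\kappa}$.
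As $Q(b+\kappa)>n$, the assertions about $g$ and $|x|^\lambda U$ follow.

Write $g$ as a superposition of indicators of centered balls. Since
$T\one_{B_1}$ is comparable to $\br x^{-\lambda}$, we get $U(x/2)\le CU(x)$.
Monotonicity of $g$ also gives $|x|^\alpha g(x)\le CU(x)$. The same holds
for $f$ and $V$. Thus, if $|x_0|=4R$, Lemma~\ref{lem:lip} applies with a
uniform $M$ to $U(x_0+R\,\cdot)/U(x_0)$ and $V(x_0+R\,\cdot)/V(x_0)$. This
proves the gradient bound. It allows us to differentiate \eqref{eq:EL} along
translations and dilations, and the latter gives \eqref{eq:mode}.

The function $Qgk_*=bQg+x\cdot\nabla g$ is $O(\br x^{-n-\varepsilon})$ and
has integral $-b\|g\|_1$. Hence $h_*\to-b$. The source $f$ is comparable to
$\br x^{-P\lambda}$. If $P\lambda>n$, the same argument gives $k_*\to-a$.
Otherwise $|x|^\lambda V\to\infty$. Then bounded sets contribute nothing to
the limit of $\cC^*h_*$, and $k_*\to-Pb$.
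\end{proof}

A similar use of convexity to the following appears in
\cite[Section~2]{GHPY}.

\begin{lemma}[Distinct solutions cross]\label{lem:cross}
If $(U_1,V_1)$ is a ground state and $(U_0,V_0)$ is a different solution,
then $U_1-U_0$ and $V_1-V_0$ each take both signs.
\end{lemma}
\begin{proof}
Otherwise \eqref{eq:EL} shows that both components are ordered in the same
direction. Use \eqref{eq:ratio} with the smaller solution as $(U,V)$, so that
$k\ge1$. We have $\int k\dd\nu\le\int g_1(V_0+V_1)<\infty$ by
Lemmas~\ref{lem:mass} and~\ref{lem:tails}. Moreover,
\[
 \int\cC k\dd\mu=\int k\dd\nu=\int h^P\dd\mu\ge\int(\cC k)^{PQ}\dd\mu .
\]
Since $\cC k\ge1$ and $PQ>1$, we get $\cC k=1$. Hence $k=h=1$, a
contradiction.
\end{proof}

\section{Comparison with a ground state}\label{sec:radial}

\begin{proposition}[Decreasing solutions]\label{prop:radial}
Every decreasing solution is a dilate of $(U_*,V_*)$.
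\end{proposition}

Finite energy is not assumed here. Let $K(s,t)=K(t,s)$ be the mean of
$|se_1-t\theta|^{-\lambda}$ over $\theta\in\Sph$. For radial $\varphi$ we
have $T\varphi(s)=\int K(s,|y|)\varphi(y)\dd y$.

\subsection{Transplantation for orders at most two}
Let $\alpha\le2$. Away from the origin,
$\Delta|x|^{-\lambda}=\lambda(2-\alpha)|x|^{-\lambda-2}\ge0$. Spherical means
of subharmonic functions increase with the radius, so
\begin{equation}\label{eq:K}
 s\longmapsto K(s,t)\quad\text{is nondecreasing on }[0,t).
\end{equation}
We also need an elementary inequality. Let $0<R\le\infty$, and let
$\varphi,w$ be radial, with $w\ge0$ nondecreasing and
$\varphi,\varphi w\in L^1(B_R)$. Integration over the superlevel sets of $w$
shows that
\begin{equation}\label{eq:layer}
 \int_{B_s}\varphi\ge0\ \ (s<R)\quad\text{and}\quad\int_{B_R}\varphi=0
 \qquad\Longrightarrow\qquad\int_{B_R}\varphi w\le0 .
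\end{equation}
The conclusion is strict if $w$ is strictly increasing and
$\varphi\not\equiv0$ in $B_R$.

Write $[W]_{R,q}=(|B_R|^{-1}\int_{B_R}W^q)^{1/q}$. For a decreasing solution
define
\[
 X(R)=\frac{[U]_{R,P+1}}{U(R)}-1,\qquad Y(R)=\frac{[V]_{R,Q+1}}{V(R)}-1
 \qquad(R>0).
\]
Both are nonnegative. Dilation by $\rho$ replaces them by $X(\rho R)$ and
$Y(\rho R)$.

\begin{lemma}[Comparison principle]\label{lem:compare}
Let $\alpha\le2$. Let $(U_1,V_1)$ be a ground state and $(U_0,V_0)$ a
different decreasing solution.
\begin{enumerate}
\item If $X_0\le X_1$ on $(0,\infty)$, then $Y_0\le Y_1$ on $(0,\infty)$.
\item If $Y_0\le Y_1$ on $(0,\infty)$, then $X_0\le qX_1$ on $(0,\infty)$
for a constant $q<1$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textit{Step 1: the basic inequality.}
Suppose $Y_0\le Y_1$, and put
$N_i(R)=\int_{B_R}g_i^r=\int_{B_R}V_i^{Q+1}$. Since
$RN_i'/N_i=n(1+Y_i)^{-Q-1}$, we have $N_1'/N_1\le N_0'/N_0$. Therefore
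$N_1/N_0$ is nonincreasing, and $(g_1/g_0)^r\le N_1/N_0$. Fix $R$ and let
$c=c(R)=(N_1(R)/N_0(R))^{1/r}$. Then $g_1\le cg_0$ outside $B_R$, and
$\varphi=g_1^r-(cg_0)^r$ satisfies the hypothesis of \eqref{eq:layer}.
Consider the competitor
\[
 \hat g=cg_0\one_{B_R}+g_1\one_{B_R^c},\qquad \|\hat g\|_r=\|g_1\|_r .
\]
Convexity of the $r$th power gives
\begin{equation}\label{eq:convex}
 g_1-cg_0\le r^{-1}(cg_0)^{1-r}\varphi,
\end{equation}
with equality only where $g_1=cg_0$. For $t\ge R$, the weight
$K(\cdot,t)(cg_0)^{1-r}$ is nondecreasing on $B_R$ by \eqref{eq:K}. Hence
\eqref{eq:layer} yields
\begin{equation}\label{eq:outside}
 U_1(t)\le T\hat g(t)\qquad(t\ge R).
\end{equation}
On the other hand, extremality of $g_1$ gives
$\|T\hat g\|_{P+1}\le C_\sharp\|g_1\|_r=\|U_1\|_{P+1}$. In view of
\eqref{eq:outside}, it follows that $[T\hat g]_{R,P+1}\le[U_1]_{R,P+1}$.

The function $W=cU_0-T\hat g=T((cg_0-g_1)\one_{B_R^c})$ is continuous and
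nonnegative. By \eqref{eq:K} and \eqref{eq:outside},
\begin{equation}\label{eq:W}
 W\le W(R)\le cU_0(R)-U_1(R)\qquad\text{on }B_R .
\end{equation}
Minkowski's inequality now gives
$c[U_0]_{R,P+1}\le[U_1]_{R,P+1}+cU_0(R)-U_1(R)$. Equivalently,
\[
 X_0(R)\le q(R)X_1(R),\qquad q(R):=\frac{U_1(R)}{c(R)U_0(R)}\le1 .
\]
This step did not use $P\le Q$. Interchanging the components therefore
proves (1).

\textit{Step 2: $\sup q(R)<1$.}
The sources $g_0,g_1$ are not proportional. Indeed, $g_1=cg_0$ and
\eqref{eq:EL} imply $c^{PQ}=c$, so that the solutions coincide.
If $q(R)=1$, then \eqref{eq:W} gives $W(R)=0$, and hence $g_1=cg_0$ outside
$B_R$. Moreover \eqref{eq:outside} is then an equality at $t=R$, which by
\eqref{eq:convex} forces $g_1=cg_0$ in $B_R$. So the continuous function
$q$ is less than one, and it remains to examine the two ends.

As $R\to0$, $c(R)$ tends to $c_0=g_1(0)/g_0(0)$, and $g_1\le c_0g_0$
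everywhere. Thus $q(R)\to U_1(0)/(c_0U_0(0))<1$.

As $R\to\infty$, $R^\lambda U_1(R)\to\|g_1\|_1$, while \eqref{eq:K} gives
\begin{equation}\label{eq:lower}
 R^\lambda U_0(R)\ge\int_{B_R}g_0 .
\end{equation}
Since $g_0$ is bounded, $N_0(R)\le C\int_{B_R}g_0$. If $g_0\notin L^1$, it
follows that $c(R)\int_{B_R}g_0\to\infty$ and $q(R)\to0$. If $g_0\in L^1$,
then $c(R)\to c_\infty>0$. Apply \eqref{eq:convex} and \eqref{eq:layer} with
$R=\infty$ and $c=c_\infty$; the integrals converge because $g_1\le c_0g_0$.
We obtain $\|g_1\|_1<c_\infty\|g_0\|_1$, so $\limsup q(R)<1$ again.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:radial} for $\alpha\le2$]
Each function $T\one_{B_t}$ is radially decreasing, and its Laplacian at the
origin equals $-\lambda|\Sph|t^{\alpha-2}<0$. By superposition and Fatou's
lemma, $\Delta U_*(0)<0$. Hence $X_*(R)/R^2$ has a positive finite limit at
zero. By Lemma~\ref{lem:tails}, $X_*(R)/R^b$ has a positive finite limit at
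infinity. Also $X_*>0$. In particular, $t\mapsto\log X_*(e^t)$ is uniformly
continuous.

Let $(U_0,V_0)$ be a decreasing solution. It is not constant, so
$X_0\not\equiv0$. Smoothness gives $X_0=O(R^2)$ at zero. By \eqref{eq:K},
$U_0\le T(g_0\one_{B_R})+U_0(R)$ on $B_R$. For $R\ge1$, the HLS inequality,
boundedness of $g_0$, and \eqref{eq:lower} therefore give
\[
 X_0(R)U_0(R)\le CR^{-a}\|g_0\|_{L^r(B_R)}\le CR^{-a}\int_{B_R}g_0
 \le CR^bU_0(R).
\]
Consequently $\Lambda(\rho)=\sup_{R>0}X_0(R)/X_*(\rho R)$ is finite and
continuous. It tends to $\infty$ as $\rho\to0$ and to $0$ as
$\rho\to\infty$. Choose $\rho$ with $\Lambda(\rho)=1$, and let $(U_1,V_1)$
be the corresponding dilate of $(U_*,V_*)$. Then $X_0\le X_1$. If the two
solutions were different, the two parts of Lemma~\ref{lem:compare} would
give $\Lambda(\rho)<1$.
\end{proof}

\subsection{Sign changes for orders above two}
Let $\alpha>2$. Write $K(s,t)=(st)^{-\lambda/2}G(\log(s/t))$, where $G(\tau)$
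is the spherical mean of $(2\cosh\tau-2\theta_1)^{-\lambda/2}$. We need
strict concavity of $\log G$, which is contained in \cite[Section~2]{Lu}.
Here is a direct proof.

Since $\lambda<n-2$, the even function $G$ is $C^1$. For $\tau>0$ we have
$G'<0$ and
\[
 G''-(\alpha-2)\coth\tau\;G'=\tfrac\lambda2\bigl(n-2-\tfrac\lambda2\bigr)G,
\]
because the integrand satisfies this equation after its spherical Laplacian
is added on the left. Thus $z=G'/G<0$ obeys
\[
 z''=\bigl((\alpha-2)\coth\tau-2z\bigr)z'-(\alpha-2)z/\sinh^2\tau .
\]
If $z'\ge0$ at some $\tau>0$, then $z'$ is positive and increasing from there
on, which contradicts $z<0$. So the odd function $z$ is strictly decreasing
on $\R$, with limits $\pm\lambda/2$. Hence $s\,\partial_s\log K(s,t)$ is
bounded, and strictly increasing in $t$.

Let $\varphi\not\equiv0$ be radial, nonnegative in $B_R$ and nonpositive
outside, with $T|\varphi|$ finite. For $s>0$ we obtain
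\begin{equation}\label{eq:vd}
 \frac{\mathrm d}{\mathrm ds}\frac{T\varphi(s)}{K(s,R)}
 =\int\frac{K(s,|y|)}{K(s,R)}\;\partial_s\log\frac{K(s,|y|)}{K(s,R)}\;
 \varphi(y)\dd y<0 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:radial} for $\alpha>2$]
Suppose that a decreasing solution $(U_0,V_0)$ differs from every dilate
$(U^\rho,V^\rho)$ of $(U_*,V_*)$. By Lemma~\ref{lem:cross},
$d_\rho=U^\rho-U_0$ and $V^\rho-V_0$ take both signs. Let $E$ be the set of
$\rho>0$ for which there are no radii $s<t$ with $d_\rho(s)<0<d_\rho(t)$.
This set is closed in $(0,\infty)$.

Let $\rho\in E$. Apply \eqref{eq:vd} first to $(U^\rho)^P-U_0^P$ and then to
$(V^\rho)^Q-V_0^Q$. For some $R$, the function $d_\rho/K(\cdot,R)$ then has
negative derivative on $(0,\infty)$. It has one zero $s_0>0$, and it is
bounded away from zero outside $[s_0/2,2s_0]$. Since $K(s,R)$ is comparable
to $\br s^{-\lambda}$, Lemma~\ref{lem:tails} shows that $d_\rho/K(\cdot,R)$
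depends continuously on $\rho$ in the supremum norm. It also does so in
$C^1[s_0/2,2s_0]$. Hence $E$ is open. Moreover $d_\rho(0)>0$ for
$\rho\in E$, so small values of $\rho$ are not in $E$.

Choose $L$ so that $s^aU_0$ increases on $(0,1/L]$ and $s^aU_*$ decreases on
$[L,\infty)$; the latter is possible since $h_*\to-b$. Let $\rho$ be large.
Then $d_\rho>0$ on $[0,L/\rho]$. On $[1/L,\infty)$ we have
$U^\rho\le C\rho^{-b}s^{-\lambda}$ and $U_0\ge cs^{-\lambda}$, so $d_\rho<0$
there. In between, $s^ad_\rho$ decreases. Thus $\rho\in E$, and we have
contradicted the connectedness of $(0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:amplitude} and Hang's theorem, a normalized extremizing pair
yields a translate of a decreasing solution. Proposition~\ref{prop:radial}
gives the stated form, since $aP=n/p$ and $bQ=n/r$. Conversely, these
transformations preserve $\cJ$ and the two norms.
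\end{proof}

\section{The linearized equations}\label{sec:linear}

In this section and the next, $(U,V)=(U_*,V_*)$, and \eqref{eq:C} refers to
this solution. The measures $\mu$ and $\nu$ have the same finite mass. Put
$\cA=PQ\,\cC^*\cC$. In terms of $k=\dot V/V\in L^1(\nu)$, the linearized
system reads $k=\cA k$ and $\dot U=QU\,\cC k$. The bounded functions $k_*$
and $\partial_iV/V$ are fixed by $\cA$.

\begin{lemma}[Compactness]\label{lem:compact}
The operator $\cC^*:L^1(\mu)\to L^1(\nu)$ is compact. Every fixed vector of
$\cA$ in $L^1(\nu)$ is bounded.
\end{lemma}
\begin{proof}
We have $V^{Q+1}\cC^*h=\int\pi_x\,h(x)\dd\mu(x)$, where
$\pi_x(y)=|x-y|^{-\lambda}g(y)/U(x)$ is a probability density. By
Scheff\'e's lemma and Lemma~\ref{lem:tails}, the map $x\mapsto\pi_x$ is
continuous into $L^1(\R^n)$ and tends to $g/\|g\|_1$ at infinity. Its range
is thus relatively compact, and so is the absolutely convex hull of its
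range. This proves compactness.

The Banach adjoint of $\cA$ is its restriction to $L^\infty\subset L^1(\nu)$.
By the Fredholm alternative, the kernels of $I-\cA$ in these two spaces have
the same finite dimension. Hence they coincide.
\end{proof}

Let $\sigma$ be a finite measure with positive continuous radial density.
For radial $k$ put
\[
 D_\sigma k(R)=\frac1{\sigma(B_R)}\int_{B_R}k\dd\sigma-k(R).
\]
In the variable $\sigma(B_R)/\sigma(\R^n)$ this is $\mathsf H-I$, where
$\mathsf H$ is the Hardy averaging operator on $L^2(0,1)$. Both
$\mathsf H\mathsf H^*$ and $\mathsf H+\mathsf H^*$ have kernel
$1/\max\{s,t\}$, and $\mathsf H^*\mathsf H$ has kernel $1/\max\{s,t\}-1$.
So $D_\sigma$ maps the radial mean-zero functions in $L^2(\sigma)$ unitarily
onto all radial functions in $L^2(\sigma)$. This is classical \cite{BHS}.
Its use here was suggested by the height-function variables of Delgadino,
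Yan and Yao \cite{DYY}.

\begin{lemma}[The radial sector]\label{lem:radial}
The radial fixed vectors of $\cA$ in $L^2(\nu)$ are the multiples of $k_*$.
\end{lemma}
\begin{proof}
\textit{Step 1: positivity.}
We claim that if $D_\nu k\ge0$ and $k$ is not constant, then
$D_\mu\cC k>0$ almost everywhere. Choose an integer $j$ with $\alpha/j\le2$.
Then $T=S^j$, where $S$ is a multiple of the Riesz potential of order
$\alpha/j$. Its radial kernel $K_S$ satisfies \eqref{eq:K}. The operator
$\cC$ is the composition of the averages
\[
 \cC'k=\frac{S(\psi k)}{S\psi},\qquad \psi=S^ig,\quad 0\le i<j .
\]
With $\phi=S^{j-1-i}f$, this average maps $L^2(\sigma)$ to $L^2(\sigma')$,
where $\dd\sigma=\psi\,S\phi\dd x$ and $\dd\sigma'=\phi\,S\psi\dd x$. These
measures lead from $\nu$ to $\mu$ as $i$ increases. The functions
$\phi,\psi,S\phi,S\psi$ are positive, continuous, and strictly decreasing.
It suffices to prove the claim for $\cC'$, $\sigma$, and $\sigma'$.

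Fix $R$ with $S(\psi|k|)(R)<\infty$, as holds for almost every $R$.
Subtracting a constant from $k$, assume that $\int_{B_R}k\dd\sigma=0$.
The hypothesis $D_\sigma k\ge0$ says that the mean of $k$ on $B_s$ is
nonincreasing in $s$. Hence $\int_{B_s}k\dd\sigma\ge0$ for $s<R$, and
$k\le0$ outside $B_R$. Put
$\gamma=\sigma'(B_R)/S\psi(R)>\int_{B_R}\phi$. By symmetry of $S$,
\[
 \sigma'(B_R)\,D_{\sigma'}\cC'k(R)=\int kw\dd\sigma,\qquad
 w=\frac{S(\phi\one_{B_R})-\gamma K_S(R,\cdot)}{S\phi}.
\]
Outside $B_R$, \eqref{eq:K} gives
$S(\phi\one_{B_R})\le K_S(R,\cdot)\int_{B_R}\phi$, so $w<0$. Inside $B_R$,
\[
 1-w=\frac{S(\phi\one_{B_R^c})+\gamma K_S(R,\cdot)}{S\phi}
\]
is positive and strictly increasing, again by \eqref{eq:K}. Using
\eqref{eq:layer} inside, we see that both regions contribute nonnegatively
to $\int kw\dd\sigma$. Since $k\not\equiv0$, one contribution is positive.
This proves the claim. The same argument applies to $\cC^*$.

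\textit{Step 2: the norm.}
For bounded $k$ of mean zero, expand
\[
 \|T(g(1+\varepsilon k))\|_{P+1}\le C_\sharp\|g(1+\varepsilon k)\|_r
\]
to second order at $\varepsilon=0$, where equality holds. This gives
$P\|\cC k\|_{L^2(\mu)}^2\le Q^{-1}\|k\|_{L^2(\nu)}^2$. Thus $0\le\cA\le I$
on mean-zero functions. Every fixed vector has mean zero, since
$\int\cA k\dd\nu=PQ\int k\dd\nu$.

Therefore $\widetilde{\cA}=D_\nu\cA D_\nu^{-1}$ is self-adjoint, has norm at
most one, and is positivity improving by Step~1. If $y$ is a fixed vector,
then $\langle|y|,\widetilde{\cA}|y|\rangle\le\langle y,\widetilde{\cA}y\rangle$.
This forces $\langle y_+,\widetilde{\cA}y_-\rangle=0$. So every nonzero fixed
vector has a strict sign, and no two of them are orthogonal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nondeg}]
By Lemma~\ref{lem:compact}, $k=\dot V/V$ is bounded. Subtracting translation
modes, we may assume that $k$ is orthogonal in $L^2(\nu)$ to
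$Z_e=-\partial_eV/V$ for every $e\in\Sph$. Let $y\mapsto\bar y$ be the
reflection in $e^\perp$. The corresponding odd part $k_e$ of $k$ is fixed by
$\cA$ and orthogonal to $Z_e$.

On odd functions, viewed on the half-space $\{x\cdot e>0\}$, the operator $T$
has the positive kernel $|x-y|^{-\lambda}-|x-\bar y|^{-\lambda}$. So $\cA$
induces there a self-adjoint, positivity improving operator $\cA_e$. It
fixes $Z_e\ge0$, whence $Z_e>0$. Integrating $|k_e|\le\cA_e|k_e|$ against
$Z_e$ shows that this inequality is an equality. Thus $k_e$ has one sign in
the half-space, and orthogonality gives $k_e=0$. As $e$ was arbitrary, $k$
is radial, and Lemma~\ref{lem:radial} applies.
\end{proof}

\section{Isolation of the ground state}\label{sec:isolation}

For $\alpha=2$ a result of the following type is proved in \cite{GHPY}.
Nothing is assumed about the solutions far from the origin. We control them
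there by testing a nonnegative Taylor remainder against the dilation mode.

\begin{proposition}[Isolation]\label{prop:isolation}
If solutions $(U_j,V_j)$ converge locally uniformly to $(U_*,V_*)$, then they
have the form \eqref{eq:orbit} for all large $j$.
\end{proposition}
\begin{proof}
\textit{Step 1: normalization.}
Choose $\psi_0,\dots,\psi_n\in C_c^\infty$ dual to the linearly independent
functions $Vk_*,\partial_1V,\dots,\partial_nV$. The maps
\[
 (t,z)\longmapsto
 \Bigl(\int\psi_i(x)\bigl[e^{bt}V_j(e^tx+z)-V(x)\bigr]\dd x\Bigr)_{0\le i\le n}
\]
converge in $C^1$ near $0\in\R^{n+1}$, as one sees by changing variables.
The limit vanishes at $0$, where its differential is the identity. After
translations and dilations tending to the identity, we may thus assume
\begin{equation}\label{eq:phase}
 \int\psi_i\,(V_j-V)=0\qquad(0\le i\le n).
\end{equation}

Suppressing $j$, put $h=U_j/U$, $k=V_j/V$, $\xi=k-1$, and
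\[
 \beta=k^Q-1-Q\xi\ge0,\qquad \beta'=h^P-1-P(h-1),\qquad
 \cB=h^P-1-PQ\,\cC\xi .
\]
We have $\int k^Q\dd\nu=\int Vg_j<\infty$ by Lemmas~\ref{lem:mass}
and~\ref{lem:tails}. By \eqref{eq:ratio}, $\xi,\beta\in L^1(\nu)$ and
$h,\beta',\cB\in L^1(\mu)$. Below, $\|\cdot\|$ denotes these $L^1$ norms.
From \eqref{eq:ratio} we also get
\begin{equation}\label{eq:xi}
 h-1=Q\,\cC\xi+\cC\beta,\qquad \cB=P\,\cC\beta+\beta',\qquad
 \xi=\cA\xi+\cC^*\cB .
\end{equation}
Moreover $\cB\ge0$, because $h^P\ge(1+\cC\xi)^{PQ}$. Testing the last
equation in \eqref{eq:xi} against $k_*$ and using \eqref{eq:mode} gives
\begin{equation}\label{eq:test}
 0=\int h_*\cB\dd\mu=\int k_*\beta\dd\nu+\int h_*\beta'\dd\mu .
\end{equation}

\textit{Step 2: $\|\cB\|=o(\|\xi\|)$ as $j\to\infty$.}
Fix $L$ such that $h_*,k_*\le-c<0$ outside $B_L$. On any fixed ball,
$\beta=o(|\xi|)$ and $\beta'=o(|h-1|)$ uniformly.
If $P\ge1$, then $\beta'\ge0$, and \eqref{eq:test} yields
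\[
 \|\beta\|+\|\beta'\|\le C\int_{B_L}\beta\dd\nu+C\int_{B_L}\beta'\dd\mu
 =o(\|\xi\|+\|h-1\|)=o(\|\xi\|+\|\beta\|).
\]
The claim follows in this case.

Let $P<1$. Then $a>b$ and $\beta'\le0$, and \eqref{eq:test} yields
\begin{equation}\label{eq:Bbound}
 \|\cB\|\le C\int_{B_L}\cB\dd\mu\le C\int_{B_L}\cC\beta\dd\mu
 \le C\int\br x^{-\lambda}\beta g\dd x .
\end{equation}
For $R\ge1$ let $A_R=B_{2R}\setminus B_R$ and $m=\int_{A_R}\beta g$. Since
$\beta g\le g_j+Qg$, Lemma~\ref{lem:mass} gives $m\le CR^b$. On $A_R$, the
function $U$ is comparable to $R^{-\lambda}$, so $\cC\beta\ge2cm$ there for
some $c>0$. By \eqref{eq:xi}, at each point of $A_R$ either
$Q|\cC\xi|\ge cm$ or $h\ge1+cm$. In the second case
$h^P-1\ge Pcm(1+cm)^{P-1}$. In both cases
\[
 mR^{-b(1-P)}\le C(\cB+|\cC\xi|).
\]
The measure $\mu(A_R)$ is comparable to $R^{-b(P+1)}$. Integration gives
\[
 mR^{-\lambda}\le CR^{b-a}\int_{A_R}(\cB+|\cC\xi|)\dd\mu .
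\]
Sum over the dyadic annuli outside a fixed ball $B_{R_0}$. Then
\eqref{eq:Bbound} becomes
\[
 \|\cB\|\le o(\|\xi\|)+CR_0^{b-a}(\|\cB\|+\|\xi\|).
\]
Since $R_0$ is arbitrary, the claim follows.

\textit{Step 3: conclusion.}
Suppose that $\xi\ne0$ for infinitely many $j$. We have
$\xi=\cC^*(PQ\,\cC\xi+\cB)$. By Step~2 and Lemma~\ref{lem:compact}, a
subsequence of $\xi/\|\xi\|$ converges in $L^1(\nu)$ to a unit vector
$\xi_\infty$ fixed by $\cA$. By \eqref{eq:phase},
$\int\psi_iV\xi_\infty=0$ for all $i$. Theorem~\ref{thm:nondeg} forces
$\xi_\infty=0$, a contradiction. So $V_j=V$ and $U_j=U$ for large $j$.
\end{proof}

\section{Classification of all positive solutions}\label{sec:segments}

It remains to show that every solution has translates and dilates converging
to the ground state.

\subsection{The symmetry defect}
The identity in this subsection is the interval comparison of
\cite{OpenAI,MW}, with the midpoint term retained as in \cite{GHPY}.

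Let $F\ge0$ be continuous, and let $\dd e$ be the uniform probability measure
on $\Sph$. For $0<\tau<F(x)$, let $I$ be the component of
$\{F>\tau\}\cap(x+\R e)$ that contains $x$. Denote its forward and backward
endpoints by $x^+$ and $x^-$. In polar coordinates about $x$,
\begin{equation}\label{eq:polar}
 \int\min\{s,|x^+-x|\}^n\dd e\le\frac{|\{F>\tau\}\cap B_s(x)|}{|B_1|}
 \qquad(0<s\le\infty).
\end{equation}
If $F$ is a source of a solution, the right side is $o(s^n)$ by
Lemma~\ref{lem:mass}. So almost every $I$ is bounded, as it is when $F$ has
compact support. For fixed $e$, let $\dd I$ be the image of
$|I|^{-1}\dd x\dd\tau$ on the set of segments. Then
$\int(\int_I\varphi)\dd I=\int F\varphi$ for $\varphi\ge0$. Define segments
$J$ and a measure $\dd J$ from a second function $H$ in the same way.

Let $c_I,c_J$ be the $e$-coordinates of the midpoints, let $c=c_I-c_J$, and
let $l,l'$ be the half-lengths. Let $d$ be the distance between the two
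lines. For $n\ge2$ we have $d>0$ almost everywhere; for $n=1$ we have $d=0$
and $\lambda<1$. In both cases
\[
 \kappa_J(s)=\int_{-l'}^{l'}\bigl((s-s')^2+d^2\bigr)^{-\lambda/2}\dd s'
\]
is continuous, even, and strictly decreasing in $|s|$. The interaction
$\Phi(c,l,l')=\int_I\int_J|x-y|^{-\lambda}=\int_{c-l}^{c+l}\kappa_J$ is $C^1$,
and
\begin{equation}\label{eq:force}
 \partial_c\Phi=\kappa_J(c+l)-\kappa_J(c-l),\qquad
 c\,\partial_c\Phi<0\quad\text{if }c\ne0 .
\end{equation}
Define the defect
\[
 \cD(F,H)=\iiint|c\,\partial_c\Phi|\dd I\dd J\dd e .
\]
Let $\cD_B$ be the part of $\cD$ coming from pairs of segments contained in a
ball $B$. The defect has the same translation and dilation invariance as
$\cJ$.

Differentiating $\Phi(tc,tl,tl')$ at $t=1$ gives
\[
 (c\,\partial_c+l\,\partial_l+l'\partial_{l'})\Phi
 =\int_I\int_J\Bigl(2-\lambda\frac{((x-y)\cdot e)^2}{|x-y|^2}\Bigr)|x-y|^{-\lambda}.
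\]
Here $\int l\,\partial_l\Phi\dd J=\frac12|I|\,(TH(x^+)+TH(x^-))$. Let $F,H$
have compact support, and integrate in $I$, $J$, and $e$. Since
$2-\lambda/n=1/p+1/r$, we obtain
\begin{equation}\label{eq:identity}
\begin{gathered}
 \cD(F,H)=\cE(F,H)+\cE(H,F)-\Bigl(\frac1p+\frac1r\Bigr)\cJ(F,H),\\
 \cE(F,H):=\int_{\R^n}\int_0^{F(x)}\int_{\Sph}TH(x^+)\dd e\dd\tau\dd x .
\end{gathered}
\end{equation}

\begin{lemma}[Vanishing defect]\label{lem:zero}
A solution with $\cD(f,g)=0$ has the form \eqref{eq:orbit}.
\end{lemma}
\begin{proof}
By \eqref{eq:force}, for almost every $e$ there is $c(e)$ such that almost
all segments of $f$ and $g$ have their midpoints on the hyperplane
$x\cdot e=c(e)$. The functions $U,V$ are superpositions of the potentials of
these segments. So they are symmetric about the hyperplane. Fatou's lemma,
applied to difference quotients, gives $\partial_eU,\partial_eV<0$ where
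$x\cdot e>c(e)$. The hyperplanes for $n$ independent directions meet at a
point $x_0$, where $\nabla V=0$. All the other hyperplanes must then contain
$x_0$. By continuity, $U$ and $V$ are radial and decreasing about $x_0$. Now
apply Proposition~\ref{prop:radial}.
\end{proof}

\subsection{A localized estimate}
For a solution put $\omega=\max\{U^{1/a},V^{1/b}\}$, which scales as an
inverse length. Set $\chi(x)=(1-|x|)_+^{n/\alpha}$ and
\[
 F_R=\chi(\cdot/R)^{aP}f,\qquad H_R=\chi(\cdot/R)^{bQ}g,\qquad
 \theta=\frac b{n+1}.
\]

\begin{lemma}[Bound for the defect]\label{lem:defect}
For every solution and every $R>0$,
\[
 \cD(F_R,H_R)\le C+CR^{-\theta}\int_{B_R}\omega^{n-\theta}.
\]
\end{lemma}
\begin{proof}
By dilation take $R=1$, and drop the subscript. Put $u=\chi^aU=F^{1/P}$,
$w=\chi^\alpha$, and $\gamma=n/(n+1)$. The function $w$ is Lipschitz. Since
$\chi^{bQ}=(1-|x|)_+^{n+an/\alpha}$, with $t=\min\{|x-y|,1\}$ we have
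\[
 |\chi(y)^{bQ}-\chi(x)^{bQ}|\le C\bigl(\chi(x)^at+t^n\bigr).
\]
Multiply by $|x-y|^{-\lambda}g(y)$ and integrate in $y$. Split the first term
at $|x-y|=\delta\le1$ and the second at $|x-y|=1$. Lemma~\ref{lem:mass} gives
$|TH-wu|\le C(\delta u+\delta^{-a})$. With $\delta=(1+u(x))^{-1/(n+1)}$, and
since $a<n$, this becomes
\begin{equation}\label{eq:approx}
 |TH-wu|\le C(1+u)^\gamma\qquad\text{on }\R^n .
\end{equation}

Let $0<\tau<F(x)$ and $s=\tau^{1/P}$, so that $u(x^+)=s<u(x)$. By
Lemma~\ref{lem:mass}, $|\{u>s\}|\le C/s$. Hence \eqref{eq:polar} gives
$\int|x^+-x|\dd e\le Cs^{-1/n}$. Applying \eqref{eq:approx} at $x^+$, we get
\[
 \int TH(x^+)\dd e\le w(x)s+Cs^{1-1/n}+C(1+s)^\gamma
 \le w(x)\tau^{1/P}+C(1+u(x))^\gamma .
\]
Now integrate in $\tau$ and $x$. Using $\int_0^F\tau^{1/P}\dd\tau=Fu/p$ and
\eqref{eq:approx} once more,
\[
 \cE(F,H)\le\frac1p\cJ(F,H)+C\int F(1+u)^\gamma
 \le\frac1p\cJ(F,H)+C\int_{B_1}(1+\omega^{n-\theta}).
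\]
In the last step we used $a(P+\gamma)=n-a/(n+1)\le n-\theta$. The same
argument bounds $\cE(H,F)$, with $1/r$ in place of $1/p$. The terms in $\cJ$
cancel in \eqref{eq:identity}.
\end{proof}

\subsection{Counting concentration points}
Call $y$ an \emph{$L$-peak} if $\omega\le2\omega(y)$ on the ball of radius
$2L/\omega(y)$ about $y$. Write $B(y)$ for the concentric ball of half that
radius. We use the doubling argument of Pol\'a\v cik, Quittner and Souplet
\cite{PQS}. From a point $x$ that is not an $L$-peak, move by at most
$2L/\omega(x)$ to a point where $\omega$ is more than twice as large. This
process stops, because $\omega$ is locally bounded. So for each $x$ there is
an $L$-peak $y$ with
\begin{equation}\label{eq:doubling}
 \omega(y)\ge\omega(x),\qquad|x-y|\le4L/\omega(x).
\end{equation}

\begin{proposition}[A ground state in the orbit closure]\label{prop:limit}
For every solution, some sequence of its translates and dilates converges
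locally uniformly to $(U_*,V_*)$.
\end{proposition}
\begin{proof}
Let $\Omega$ be the closure of the orbit in the set of solutions, for locally
uniform convergence. It is invariant under translations and dilations.
Suppose that $(U_*,V_*)\notin\Omega$. By Lemma~\ref{lem:zero}, every element
of $\Omega$ then has $\cD(f,g)>0$.

Move an $L$-peak to the origin, dilate so that $\omega(0)=1$, and let
$L\to\infty$. By compactness, $\Omega$ contains a solution with $\omega\le2$.
From now on $(U,V)$ is this solution.

\textit{Step 1: each peak carries a definite defect.}
We claim that there is $L\ge1$ such that
\begin{equation}\label{eq:peak}
 \cD_{B(y)}(F_R,H_R)\ge1/L
\end{equation}
for all $R>0$ and all $L$-peaks $y$ with $|y|\le R/2$ and $R\omega(y)\ge L$.
Otherwise take counterexamples with $L\to\infty$ and rescale them as above.
Along a subsequence the solutions converge to an element of $\Omega$, with
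sources $f_\infty,g_\infty$. The rescaled cutoffs converge to a positive
constant. Thus the rescaled $F_R,H_R$ converge locally uniformly to positive
multiples $F,H$ of $f_\infty,g_\infty$.

The restriction of $F$ to a line has only countably many local minimum
values. For every other level $\tau$, there are points with $F<\tau$
arbitrarily close to each endpoint of a bounded segment. So for almost every
$(x,\tau,e)$ with $0<\tau<F(x)$, the approximating segments converge to the
segment of $F$. The same holds for $H$. The function
$|c\,\partial_c\Phi|/(|I||J|)$ is continuous in the endpoints. Fatou's lemma
now gives $\cD(f_\infty,g_\infty)=0$, a contradiction.

\textit{Step 2: a finite family of peak balls.}
Fix this $L$, and choose a maximal disjoint family of balls $B(y_i)$ centered
at $L$-peaks. If two such balls $B(y)$ and $B(y')$ meet, the definition of a
peak shows that $\omega(y)$ and $\omega(y')$ differ by at most a factor two.
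By maximality and \eqref{eq:doubling}, for each $x$ there is $i$ with
\begin{equation}\label{eq:cover}
 \omega(y_i)\ge\omega(x)/2,\qquad|x-y_i|\le7L/\omega(x).
\end{equation}
Let $N(R)$ be the number of $i$ with $|y_i|\le R/2$ and $R\omega(y_i)\ge L$.
By \eqref{eq:peak} and Lemma~\ref{lem:defect},
\begin{equation}\label{eq:count}
 N(R)\le C+CR^{-\theta}\int_{B_R}\omega^{n-\theta}\le C(1+R)^n .
\end{equation}
By \eqref{eq:cover}, $|\{x\in B_R:\omega>s\}|\le CN(4R)s^{-n}$ for
$s\ge7L/R$. Split the integral in \eqref{eq:count} at the level
$s=7L(1+N(4R))^{1/n}/R$. This gives
\[
 1+N(R)\le C\bigl(1+N(4R)\bigr)^{1-\theta/n}.
\]
After $j$ iterations,
$\log(1+N(R))\le C'+(1-\theta/n)^j\log(1+N(4^jR))$. The last term tends to
zero by \eqref{eq:count}. Hence $N$ is bounded, and the family is finite.
Now \eqref{eq:cover} gives $\omega\le C\br x^{-1}$.

\textit{Step 3: the defect vanishes.}
This step is an infinitesimal form of continuous Steiner symmetrization
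\cite{Brock,CHVY}. By Step~2 and Lemma~\ref{lem:lip}, applied after dilation,
\[
 U|\nabla f|+V|\nabla g|\le C\br x^{-n-1}.
\]
Fix $e$, and consider the segments of $f$ and $g$, all of which are bounded.
By \eqref{eq:force} and the coarea formula on lines,
\[
 \iint|\partial_c\Phi|\dd I\dd J\le\int\bigl(U(x^+)+U(x^-)\bigr)\dd I
 \le2\int U|\partial_ef|<\infty .
\]
For each $I$ we have $\int\partial_c\Phi\dd J=U(x^+)-U(x^-)=0$, because $f$
takes the same value at both endpoints. Likewise $\int\partial_c\Phi\dd I=0$
for each $J$. By Fubini's theorem,
\[
 \iint(\tanh c_I-\tanh c_J)\,\partial_c\Phi\dd I\dd J=0 .
\]
By \eqref{eq:force}, the integrand is negative wherever $c_I\ne c_J$. Hence
$\cD(f,g)=0$, which contradicts $(U,V)\in\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By Hang's regularity theorem, the pair is smooth and positive. By
Proposition~\ref{prop:limit}, a sequence of its translates and dilates
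converges locally uniformly to $(U_*,V_*)$. By
Proposition~\ref{prop:isolation}, some member of this sequence has the form
\eqref{eq:orbit}. Therefore so does $(U,V)$.
\end{proof}

\end{document}
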